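\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}

\title{Constant-Speed Ballistic Annihilation Obeys the Boltzmann Decay Law\\ in Three or More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Studied since the 1980s, ballistic annihilation is a deterministic gas in which particles travel along straight lines and vanish in pairs when they touch. It is conjectured that, outside of dimension one, the Boltzmann equation becomes exact at long times, however dense the gas is at the start. Rigorous derivations of the equation, on the other hand, require the density to tend to zero and last for a bounded number of mean free times.

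In this paper, we prove the conjecture in every dimension $d\ge3$, for isotropic velocities whose speeds are bounded away from $0$ and $\infty$. In particular, balls of unit diameter and unit speed in $\R^3$, started from a Poisson process of any intensity, have density $(1+o(1))\,3/(4\pi t)$ at time $t$. The proof also covers the two-species reaction $A+B\to\emptyset$.
\end{abstract}

\section{Introduction}

Ballistic annihilation is perhaps the simplest model of a reacting gas. Balls of diameter $1$ are centered at the points of a Poisson process of intensity $\lambda$ in $\R^d$, and receive independent velocities from a distribution $\nu$. Each ball moves at constant velocity until it runs into another one, and then both disappear. In the two-species version, each ball also receives a uniformly random type in $\{A,B\}$, and balls of the same type pass through each other. Nothing random happens after time $0$. The basic question is how quickly the density $n(t)$ of surviving particles decays.

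Kinetic theory offers an answer. Let $q_t(v)$ be the probability that a particle of velocity $v$ is alive at time $t$, so that $n(t)=\lambda\int q_t\,d\nu$. If particles that are about to collide had independent histories, then $q_t$ would solve the Boltzmann equation
\begin{equation}\label{eq:boltzmann}
 -\partial_tq_t(v)=R_t(v)\,q_t(v),\qquad\text{where}\quad R_t(v):=\lambda\sigma\int|v-v'|\,q_t(v')\,\nu(dv').
\end{equation}
Here $\sigma$ is the volume of the unit ball in $\R^{d-1}$ for one species, and half of that volume for two. When $\nu$ is uniform on the unit sphere, the equation reads $n'=-\kappa n^2$, with
\[
 \kappa:=\sigma\iint|v-v'|\,\nu(dv)\,\nu(dv'),
\]
and it predicts $n(t)\sim1/(\kappa t)$.

On the line, this prediction is false. Elskens and Frisch showed in 1985 that, with velocities $\pm1$, the density has order $t^{-1/2}$ \cite{EF}. The survivors end up in long convoys that move in a common direction, so collisions are much rarer than independence would suggest.

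In higher dimensions, the Boltzmann equation is the standard description of the model \cite{BRL,KS,Trizac,PTD,Coppex}. Piasecki, Trizac, and Droz \cite{PTD} argued in 2002 that it should become \emph{exact} at long times, because the reaction dilutes the gas, and molecular-dynamics simulations support this \cite{Trizac,PTD,Coppex}. The rigorous theory \cite{MT}, however, concerns a different regime: one first sends the density to zero, and then watches a bounded number of mean free times. At a fixed density, the early collisions create strong correlations, and by time $t$ the fate of one particle can depend on order $t^d$ others. To our knowledge, not even the order of magnitude of $n(t)$ has been established for any $d\ge2$.

\paragraph{This paper: the Boltzmann law at every density.}
We prove the prediction, including its constant, in three or more dimensions. All of our results hold both for one species and for two.

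\begin{theorem}\label{thm:main}
Let $d\ge3$, let $\lambda>0$, and let $\nu$ be uniform on the unit sphere. Then, as $t\to\infty$,
\[
 n(t)=\frac{1+O(t^{-1/31})}{\kappa t}.
\]
\end{theorem}

For one species in $\R^3$, the constant is $\kappa=4\pi/3$. The initial density affects only the error term. When there are several speeds, we show that equation \eqref{eq:boltzmann} itself holds asymptotically, on time windows that are much shorter than the mean free time. We write $O(t^{-\infty})$ for a quantity that is $O(t^{-m})$ for every $m$.

\begin{theorem}\label{thm:general}
Let $d\ge3$, let $\lambda>0$, and let $\nu$ be rotation invariant and supported on $\{a\le|v|\le1\}$ for some $a>0$. Then $n(t)=\Theta(1/t)$. Moreover, with $g=t^{14/15}$, and uniformly over $a\le|v|\le1$,
\[
 \frac{q_t(v)-q_{t+g}(v)}{g}=\bigl(1+O(t^{-1/31})\bigr)R_t(v)\,q_t(v)+O(t^{-\infty}).
\]
\end{theorem}

Two cases of the conjecture are not covered and remain open: the plane, and velocity distributions such as the Maxwellian that allow arbitrarily slow or fast particles.

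The difficulty in both theorems is one of conditioning. It is easy to compute the average flux of particles toward a fixed trajectory. What we need is the flux toward a particle that \emph{has survived}, which is an event of probability about $1/t$. We deal with this by considering, in place of the surviving particles, the set of all trajectories along which an extra particle \emph{would} have survived. We call these trajectories safe. A given trajectory is approached by only a handful of real particles, but by a great many safe trajectories. We show that the measure of the latter is so concentrated that conditioning on a polynomially unlikely event cannot shift it.

Concentration comes from two observations. The first is a conservation law: if one particle is added at time $0$, then at every later time the set of survivors changes by exactly one particle. The second is geometric: very few trajectories meet both the path of this discrepancy and the trajectory that we are watching.

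In three dimensions, these observations show only that $n(t)\le t^{-1/2+o(1)}$. But a bound on the density can be fed back into the argument. If $n(t)=O(t^{-\beta})$, then the discrepancy changes hands less often, and most of the trajectories that it meets were unsafe anyway. This improves the exponent from $\beta$ to nearly $\min(1,\beta^2+1/2)$, and a few rounds bring it to $1$. At no point does the argument need the initial density to be small.

The analysis is organized as follows. Section~\ref{sec:spread} turns a bound on the density into an upper bound on the safe part of a spread-out family of trajectories. Section~\ref{sec:one} bounds the effect of adding a particle, and Section~\ref{sec:conc} deduces concentration. Section~\ref{sec:boot} carries out the iteration, and Section~\ref{sec:finish} proves the two theorems.

\paragraph{Related work.}
Most rigorous work on the particle system is one-dimensional; see, for example, the solution of the three-speed model by Haslegrave, Sidoravicius, and Tournier \cite{HST}. In higher dimensions, the closest result is that of Matthies and Theil \cite{MT}, who derived \eqref{eq:boltzmann} in the low-density (Boltzmann--Grad) limit. For elastic hard spheres, the same limit was treated by Lanford for short times \cite{Lanford}, and by Deng, Hani, and Ma for long times \cite{DHM}.

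When the particles perform random walks, exact asymptotics at a fixed density are known in high enough dimension, both for coalescence \cite{BG,BK} and for two-species annihilation \cite{BL}. Those proofs draw on the fresh randomness of the walks, which has no counterpart here.

Several of our ingredients have appeared elsewhere. Following a single discrepancy is a standard device for annihilating systems; see Cabezas, Rolla, and Sidoravicius \cite{CRS}. The locality argument in Section~\ref{sec:prelim} is the descending-chain argument of H\"aggstr\"om and Meester \cite{HM}. Hu et al.\ \cite{Hu} pair a conservation law with a bound on the overlaps of probe sets in their analysis of quadratic probing, and Lemma~\ref{lem:overlap} is an overlap bound of that kind. Finally, tracking degrees precisely and codegrees crudely is familiar from the analysis of random greedy processes \cite{Bohman}.

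\section{Preliminaries}\label{sec:prelim}

Throughout, $d$, $\lambda$, $\nu$, and $a$ are as in Theorem~\ref{thm:general}. Positive constants $c$ and $C$ may depend on them, and may change from line to line.

A \defn{line} is a pair $z=(x,v)$ with $a\le|v|\le1$, together with a type if there are two species. Its position at time $r$ is $z(r)=x+rv$, and we say that it \defn{starts} at $x$. The \defn{particles} form a Poisson process $\omega$ of lines, with intensity $\mu=\lambda\,dx\,\nu(dv)$ and uniform types. We write $\mu_u$ for the same measure with $\nu$ replaced by the uniform distribution on the sphere of radius $u$. Thus $\mu$ is an average of the measures $\mu_u$ over $u\in[a,1]$.

The \defn{collision time} $\tau(z,y)$ is the first time at which the lines $z$ and $y$ are at distance $1$. We set $\tau(z,y)=\infty$ if there is no such time, if their types do not react, or if they start within distance $1$. (So two balls that overlap initially ignore each other.) If $z$ has velocity $v$ and $I\subset(0,\infty)$ is an interval, then computing the volume of the collision cylinder gives
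\begin{equation}\label{eq:flux}
 \mu\{y:\tau(z,y)\in I,\ y\text{ has velocity in }dv'\}=\lambda\sigma\,|I|\,|v-v'|\,\nu(dv').
\end{equation}
Almost surely, no two pairs of particles have the same finite collision time.

We often use the Mecke formula \cite[Theorem 4.4]{LP}: for $f\ge0$, the expected sum of $f(y_1,\dots,y_k,\omega)$ over $k$-tuples of distinct particles is
\[
 \int\E f\bigl(y_1,\dots,y_k,\omega\cup\{y_1,\dots,y_k\}\bigr)\,\mu(dy_1)\cdots\mu(dy_k).
\]

\paragraph{Chains and locality.}
A finite configuration evolves by going through the pairs in order of collision time, and annihilating each pair whose members are both still alive. To pass to infinite configurations, we need to know how far information can travel.

A \defn{chain} from a line $z$ up to time $t$ is a sequence $z=b_0,b_1,\dots,b_k$ of distinct lines, with $b_1,\dots,b_k\in\omega$, such that the times $\tau(b_{i-1},b_i)$ are at most $t$ and are either increasing or decreasing. Its length is $k$, and $b_k$ starts within distance $2t+k$ of $z(0)$. By \eqref{eq:flux} and the Mecke formula, the expected number of such chains is at most
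\begin{equation}\label{eq:chains}
 2\,\frac{(2\lambda\sigma t)^k}{k!}\le2e^{-k}\qquad\text{for }k\ge2e^2\lambda\sigma t.
\end{equation}

A particle $z$ is dead at time $t$ exactly when some particle $y$ with $\tau(z,y)\le t$ is alive just before time $\tau(z,y)$. This recursion visits only particles on decreasing chains from $z$, since erasing a loop keeps the times decreasing. By \eqref{eq:chains}, there are almost surely finitely many such particles. The recursion therefore defines the evolution of $\omega$, which is also the limit of the evolutions of its restrictions to large balls.

\paragraph{Safe lines.}
A line $z$ is \defn{safe} at time $t$ if no particle $y\in\omega$ with $\tau(z,y)\le t$ is alive just before time $\tau(z,y)$. The safe lines form a set $\cS_t=\cS_t(\omega)$, which shrinks as $t$ grows. Applying \eqref{eq:chains} with $k$ a large multiple of $t$ gives the following.

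\begin{lemma}[Locality]\label{lem:local}
There is a constant $C_0$ such that, for every line $z$ and every $t\ge1$, the following holds with probability at least $1-e^{-t}$. All particles on chains from $z$ up to time $t$ start within distance $C_0t$ of $z(0)$. In particular, deleting particles that start farther away does not affect whether $z\in\cS_t$.
\end{lemma}

Added particles have no effect on the others until one of the added particles is annihilated. This gives the connection between safety and survival.

\begin{observation}\label{obs:safe}
Fix lines $z_1,\dots,z_k$. Barring ties between collision times, they are all alive at time $t$ in $\omega\cup\{z_1,\dots,z_k\}$ if and only if they all lie in $\cS_t(\omega)$ and $\tau(z_i,z_j)>t$ for $i\ne j$. Also, if $y\in\cS_t(\omega)$, then $\cS_t(\omega\cup\{y\})\subseteq\cS_t(\omega)$.
\end{observation}

Thus $q_t(v)=\Pr[(0,v)\in\cS_t]$. By symmetry this depends only on $|v|$, so every set $A$ of lines satisfies
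\begin{equation}\label{eq:mean}
 \E\,\mu(A\cap\cS_t)\le\frac{n(t)}{\lambda}\,\sup_u\mu_u(A).
\end{equation}

\paragraph{Conservation of the discrepancy.}
The next lemma describes what happens when one particle is added.

\begin{lemma}\label{lem:discrepancy}
Let $\omega'=\omega\cup\{x\}$. Almost surely, at every time, the sets of living particles in $\omega$ and in $\omega'$ differ in exactly one particle, which we call the \defn{discrepancy}. The successive discrepancies form an increasing chain $x=b_0,b_1,\dots$. The particle $b_i$ takes over at time $\tau(b_{i-1},b_i)$, and until then it is alive in both systems.
\end{lemma}

\begin{proof}
For a finite configuration, go through the pairs in order. A pair that avoids the current discrepancy is treated alike in the two systems. A pair consisting of the discrepancy and a dead particle changes nothing. Finally, suppose that the discrepancy $b$ meets a living particle $b'$. Both die in the system where $b$ was alive, while $b'$ lives on in the other system. So $b$ is now dead in both, and $b'$ is the new discrepancy.

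The infinite case follows by taking limits, since only finitely many particles lie on chains from $x$ up to any given time.
\end{proof}

\paragraph{Moment bounds.}
We regard $t$ as a large parameter. For a random variable $X$ and a deterministic $Y>0$, write $X\prec Y$ if
\[
 \|X\|_p\le C_{p,\eps}\,t^\eps\,Y\qquad\text{for all }p\ge1\text{ and }\eps>0,
\]
uniformly in any lines and time intervals on which $X$ depends. By H\"older's inequality, such bounds can be multiplied. They also pass to the maximum of $t^{O(1)}$ variables, because $p$ can be taken large. If $X\prec Y$ and $Y\le t^{O(1)}$, then Markov's inequality shows that, for every event $E$ and every fixed $\eps>0$,
\begin{equation}\label{eq:condition}
 \E\bigl[|X|\,\ind_E\bigr]\le t^\eps\,Y\Pr[E]+O(t^{-\infty}).
\end{equation}

We need two classical inequalities, both for $p\ge2$. Rosenthal's inequality \cite{Rosenthal} says that independent nonnegative variables $Y_i$ satisfy
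\begin{equation}\label{eq:rosenthal}
 \Bigl\|\sum_iY_i\Bigr\|_p\le C_p\Bigl(\sum_i\E Y_i+\Bigl(\sum_i\|Y_i\|_p^p\Bigr)^{1/p}\Bigr).
\end{equation}
Burkholder's inequality \cite{Burkholder}, followed by the triangle inequality in $L^{p/2}$, says that martingale differences $D_i$ satisfy
\begin{equation}\label{eq:burkholder}
 \Bigl\|\sum_iD_i\Bigr\|_p\le C_p\Bigl(\sum_i\|D_i\|_p^2\Bigr)^{1/2}.
\end{equation}

\section{An Upper Bound for Spread-Out Families of Lines}\label{sec:spread}

In this section and the next two, we fix $\beta\in[0,1)$ and assume that
\begin{equation}\label{eq:H}
 n(r)\le Cr^{-\beta}\qquad\text{for all }r\ge1.\tag{$H_\beta$}
\end{equation}
This is trivially true for $\beta=0$. Our first goal is to upgrade it from a statement about means to a statement about all moments.

For a set $A$ of lines and a region $B\subseteq\R^d$, let $A_B$ be the set of lines in $A$ that start in $B$. Call $A$ \defn{$M$-spread} if $\mu_u(A_B)\le M\rho^\beta$ for every speed $u$ and every ball $B$ of radius $\rho\ge1$.

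\begin{proposition}\label{prop:spread}
Let $s\ge1$, and let $A$ be an $M$-spread set of lines that all start in one ball of radius $10s$. Then, for all $p\ge1$ and $\eps>0$,
\[
 \|\mu(A\cap\cS_s)\|_p\le C_{p,\eps}\,s^\eps M.
\]
\end{proposition}

The idea is that, up to time $r$, regions that are much farther than $r$ apart evolve independently. We use this at a bounded number of scales.

\begin{proof}
Fix an integer $m\ge2$, and assume that $p\ge2$. Let $L=\lceil s^{1/m}\rceil$ and $r_j=L^j$. The claim is trivial for bounded $s$, so we may assume that $r_{m-1}\le s\le r_m$. Consider nested grids of cubes with side lengths $r_1,\dots,r_m$, and set
\[
 Z_j=\sup\bigl\{\|\mu(A_Q\cap\cS_{r_{j-1}})\|_p:Q\text{ is a grid cube of side }r_j\bigr\}.
\]
Since $A$ is $M$-spread, $Z_1\le CML$.

To bound $Z_{j+1}$, split a cube of side $r_{j+1}$ into $L^d$ cubes $Q$ of side $r_j$, and let $Y_Q=\mu(A_Q\cap\cS_{r_j})$. The safe set shrinks with time, so $\|Y_Q\|_p\le Z_j$. By \eqref{eq:mean} and \eqref{eq:H},
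\[
 \sum_Q\E Y_Q\le Cr_j^{-\beta}\cdot Mr_{j+1}^\beta\le CML.
\]
Define $Y'_Q$ in the same way as $Y_Q$, but using only the particles that start within distance $C_0r_j$ of $Q$. Lemma~\ref{lem:local} and Minkowski's inequality give
\[
 \sum_Q\|Y_Q-Y'_Q\|_p\le\sum_Q\mu(A_Q)\,e^{-r_j/p}\le CMLr_je^{-r_j/p}\le C_pML.
\]
The cubes $Q$ can be divided into $O(1)$ classes, within each of which the $Y'_Q$ are independent. Applying \eqref{eq:rosenthal} to each class yields
\[
 Z_{j+1}\le C_p\bigl(ML+L^{d/p}Z_j\bigr).
\]
Hence $Z_m\le C_{p,m}\,Ms^{1/m+d/p}$.

The starting points of $A$ are covered by $O(1)$ cubes of side $r_m$, and $\cS_s\subseteq\cS_{r_{m-1}}$. So $\|\mu(A\cap\cS_s)\|_p\le CZ_m$. It remains to take $m$ large and to increase $p$ if necessary, so that $1/m+d/p\le\eps$.
\end{proof}

\paragraph{Lines that approach a given line.}
For a line $b$ and a time interval $J$, define the \defn{tube}
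\[
 U(b,J)=\{y:|y(r)-b(r)|\le2\text{ for some }r\in J\}.
\]
If $r,h\ge1$ and $B$ is a ball of radius $\rho\ge1$, then
\begin{equation}\label{eq:tube}
 \mu_u\bigl(U(b,[r,r+h])_B\bigr)\le Ch\min(1,\rho/r)^{d-1}.
\end{equation}
Indeed, a line in this tube is within distance $4$ of $b$ at one of the $O(h)$ times $r,r+1,\dots$. Fix that time. Since the line starts in $B$, its velocity is confined to a spherical cap of diameter $O(\rho/r)$. For each velocity, its starting point is confined to a set of volume $O(1)$. This proves \eqref{eq:tube}.

We will apply this to all lines $b$ at once. Define
\[
 X(r,h)=\sup_{b:\,|b(0)|\le t^2}\mu\{y\in\cS_r:r<\tau(b,y)\le r+h\}.
\]

\begin{corollary}\label{cor:degree}
For $1\le h\le r\le t$, we have $X(r,h)\prec hr^{-\beta}$.
\end{corollary}

\begin{proof}
There is a net of $t^{O(1)}$ lines such that every $b$ in the supremum stays within distance $1$ of some net line $b'$ throughout $[0,2t]$. The set measured for $b$ then lies in $U(b',[r,r+h])\cap\cS_r$. By \eqref{eq:tube}, this tube is $Chr^{-\beta}$-spread, and its lines start within distance $10r$ of $b'(0)$. Apply Proposition~\ref{prop:spread} and take the maximum over the net.
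\end{proof}

\section{Bounding the Effect of One Particle}\label{sec:one}

We now introduce the quantity that we will show to be concentrated. Fix $\delta\in(0,1/4)$, and set
\[
 g=t^{1-\delta},\qquad s=t-g,\qquad\theta=t^{-\delta},\qquad\eta=\frac1{\theta g}=t^{2\delta-1}.
\]
Two lines $z$ and $y$, with velocities $v$ and $v'$, are \defn{linked} if
\begin{equation}\label{eq:linked}
 t<\tau(z,y)\le t+g,\qquad|(v-v')\cdot v|\ge\theta,\qquad|(v-v')\cdot v'|\ge\theta.
\end{equation}
This relation is symmetric. Fix a line $z=(0,v)$, let $N$ be the set of lines linked to $z$, and define the \defn{incoming flux}
\[
 F=F(\omega)=\mu(N\cap\cS_s).
\]
Note that safety is tested at time $s$, which precedes the collisions by at least $g$. For large $t$, all lines of $N$ start within distance $10s$ of the origin.

The last two conditions in \eqref{eq:linked} exclude little. For a fixed speed $|v'|$, each fails only when the cosine of the angle between $v$ and $v'$ lies in an interval of length $O(\theta)$. Since $d\ge3$, this cosine has a bounded density, so only an $O(\theta)$ fraction of the directions is excluded. The average of $|v-v'|$ over all directions lies in $[a,2]$. Therefore \eqref{eq:flux} gives, for large $t$,
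\begin{equation}\label{eq:EF}
 c\,g\,n(s)\le\E F\le C\,g\,n(s).
\end{equation}

The main result of this section bounds the change in $F$ caused by one particle. In the statement, $K$ counts the straight pieces of the discrepancy's path, and $W$ bounds the effect of one piece.

\begin{proposition}\label{prop:one}
There are nonnegative functions $K$ and $W$ of the configuration, with
\[
 K(\omega)\prec t^{1-\beta}\qquad\text{and}\qquad W(\omega)\prec t^{2\delta+\beta-\beta^2}\eta^{d-1},
\]
such that the following holds almost surely. If $\omega'=\omega\cup\{x\}$ and $|x(0)|\le t^{3/2}$, then
\[
 |F(\omega')-F(\omega)|\le K(\omega')\bigl(W(\omega)+W(\omega')\bigr).
\]
\end{proposition}

\subsection{The Overlap of Two Tubes}

We begin by showing that a line of $N$ is nearly determined by its speed and by its position at any one time.

\begin{lemma}\label{lem:rigid}
Fix a speed $u$, a time $r\in[0,s]$, a point $w$, and a radius $\rho\ge1$. The velocities of the lines $y\in N$ that have speed $u$ and satisfy $|y(r)-w|\le\rho$ lie in two sets of diameter at most $20\eta\rho$.
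\end{lemma}

\begin{proof}
Let $\xi=2\rho/g$, so that the claimed diameter is $10\xi/\theta$. We may assume that $\xi\le\theta/2$, since otherwise the claim is trivial. Let $v'$ be the velocity of $y$, and let $\tau=\tau(z,y)$. The vector $y(r)-z(r)+(\tau-r)(v'-v)$ has length $1$, and $\tau-r\ge g$. Hence
\[
 \Bigl|v'-v-\frac{z(r)-w}{\tau-r}\Bigr|\le\frac{\rho+1}{g}\le\xi.
\]
Choose a unit vector $e$ of which $z(r)-w$ is a multiple. The component of $v'-v$ orthogonal to $e$ has length at most $\xi$. So
\[
 \theta\le|(v'-v)\cdot v'|\le2|e\cdot v'|+\xi,
\]
and therefore $|e\cdot v'|\ge\theta/4$.

Divide the velocities into two sets according to the sign of $e\cdot v'$. If $v'$ and $v''$ are in the same set, then their components orthogonal to $e$ differ by at most $2\xi$. Because $|v'|=|v''|\le1$, it follows that $|(e\cdot v')^2-(e\cdot v'')^2|\le4\xi$, and thus $|e\cdot(v'-v'')|\le8\xi/\theta$. Altogether, $|v'-v''|\le10\xi/\theta$.
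\end{proof}

\begin{lemma}\label{lem:overlap}
Let $b$ be any line, let $J\subseteq[0,s]$ be an interval of length at most $\ell$, where $\ell\ge1$, and let $A=N\cap U(b,J)$. For every speed $u$ and every ball $B$ of radius $\rho\ge1$,
\[
 \mu_u(A_B)\le C\,t^{2\delta}\eta^{d-1}\min(\ell,\rho).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rigid}, each fixed time $r\in[0,s]$ satisfies
\begin{equation}\label{eq:onetime}
 \mu_u\{y\in N:|y(r)-b(r)|\le4\}\le C\eta^{d-1}.
\end{equation}
Summing over $O(\ell)$ times that are spaced one unit apart gives $\mu_u(A)\le C\ell\eta^{d-1}$.

For the bound in terms of $\rho$, apply Lemma~\ref{lem:rigid} at time $0$. It divides the lines of $A_B$ with speed $u$ into two groups. Choose a line $y^*$ in one of the groups. Every $y$ in that group has velocity within $20\eta\rho$ of the velocity of $y^*$, and so stays within distance $2\rho+20\eta\rho t\le22t^{2\delta}\rho$ of $y^*$ during $[0,s]$.

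Let $\rho'=24t^{2\delta}\rho$, and let $J'$ be the interval of times in $J$ at which $b$ is within distance $\rho'$ of $y^*$. It contains every time in $J$ at which $y$ is within distance $2$ of $b$. Over the course of $J'$, the vector $b(r)-y^*(r)$ moves by at most $2\rho'$, and $y(r)-y^*(r)$ moves by at most $\rho'$. Cut $J'$ into $\lceil3\rho'\rceil$ equal pieces. On each piece, $y(r)-b(r)$ moves by at most $1$, so $y$ is within distance $3$ of $b$ at one of the endpoints. Summing \eqref{eq:onetime} over these $O(\rho')$ endpoints, and over the two groups, completes the proof.
\end{proof}

\subsection{The Length of the Discrepancy's Chain}

Call an increasing chain $b_0,\dots,b_k$ \defn{live} if, for each $i\ge1$, the particle $b_i$ is alive just before time $\tau(b_{i-1},b_i)$. Let $K_0$ be the greatest length of a live chain up to time $t$ whose first line is a particle that starts within distance $t^{3/2}$ of the origin.

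\begin{lemma}\label{lem:length}
We have $K_0\prec t^{1-\beta}$.
\end{lemma}

\begin{proof}
By \eqref{eq:chains} and the Mecke formula, $\|K_0\|_p\le C_pt$ for every $p$. For the same reason, except with probability $O(t^{-\infty})$, all of the chains in question consist of particles that start within distance $t^2$ of the origin.

Fix $\eps>0$. Cover $(0,t]$ by consecutive windows $(r,r+h]$, where $h=r^\beta t^{-\eps}$ if this is at least $1$, and $h=t^{-\eps}$ otherwise. In both cases $t^{-2\eps}\max(1,r)^\beta\le h\le\max(1,r)$, so there are $O(t^{1-\beta+2\eps})$ windows. Every window satisfies $X(r,h)\prec t^{-\eps}$. This follows from Corollary~\ref{cor:degree} in the first case, and from \eqref{eq:flux} in the second.

Suppose that $j+1$ of the collision times of a live chain fall in one window $(r,r+h]$. Then there are $j+1$ distinct particles, all alive at time $r$, such that consecutive ones have their collision time in the window. By the Mecke formula and Observation~\ref{obs:safe}, the expected number of such sequences, with all starting points within distance $t^2$ of the origin, is at most
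\[
 Ct^{2d}\,\E\bigl[X(r,h)^j\bigr]\le C_j\,t^{2d-j\eps/2}.
\]
Given any $m$, we can choose a constant $j$ so that, with probability $1-O(t^{-m})$, no window contains such a sequence. On that event $K_0=O(jt^{1-\beta+2\eps})$. Together with the bound $\|K_0\|_{2p}\le C_pt$ and the Cauchy--Schwarz inequality, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Let $\ell=t^\beta$, and divide $[0,s]$ into at most $t^{1-\beta}+1$ intervals $J$ of length at most $\ell$. Define
\[
 K=K_0+t^{1-\beta}+1,\qquad W=\sup_{b,J}\ \mu\{y\in N\cap\cS_s:|y(r)-b(r)|\le1\text{ for some }r\in J\},
\]
where $b$ ranges over all lines. Lemma~\ref{lem:length} gives the bound on $K$.

For $W$, only lines $b$ that start within distance $O(t)$ of the origin matter. As in Corollary~\ref{cor:degree}, it suffices to bound $\mu(N\cap U(b,J)\cap\cS_s)$ for each $b$ in a net of polynomial size. Since $\min(\ell,\rho)\le\ell^{1-\beta}\rho^\beta$, Lemma~\ref{lem:overlap} shows that $N\cap U(b,J)$ is $M$-spread for $M=Ct^{2\delta}\eta^{d-1}\ell^{1-\beta}$. Proposition~\ref{prop:spread} now gives the bound on $W$.

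Finally, suppose that $y\in N$ is safe at time $s$ in exactly one of $\omega$ and $\omega'$. Then, at some time $r\le s$, the line $y$ touches a particle that is alive just before $r$ in exactly one of the two systems. That particle is the discrepancy. By Lemma~\ref{lem:discrepancy}, the successive discrepancies form a live chain in $\omega'$. Cut $[0,s]$ at the collision times of this chain and at the endpoints of the intervals $J$. This produces at most $K(\omega')$ pieces, and the lines $y$ that correspond to any one piece have measure at most $W(\omega)+W(\omega')$.
\end{proof}

\section{A Concentration Bound for the Incoming Flux}\label{sec:conc}

Only $O(t^d)$ particles can influence $F$, and their effects add up like the steps of a martingale. This gives the following bound, which is where the assumption $d\ge3$ is essential.

\begin{proposition}\label{prop:conc}
Under \eqref{eq:H}, and uniformly in $v$, we have $F-\E F\prec t^{1/2-\beta^2+6\delta}$.
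\end{proposition}

\begin{proof}
Cover the ball of radius $(C_0+10)t$ about the origin by disjoint unit cubes $Q_1,\dots,Q_m$, where $m=O(t^d)$. Let $\mathcal F_i$ be generated by the particles that start in $Q_1,\dots,Q_i$ or outside all of the cubes.

By Lemma~\ref{lem:local}, deleting the particles outside the cubes changes $F$ by at most $\mu(N)e^{-s/p}$ in $L^p$. Hence $\|\E[F\mid\mathcal F_0]-\E F\|_p=O(t^{-\infty})$. It remains to bound the sum of the martingale differences $D_i=\E[F\mid\mathcal F_i]-\E[F\mid\mathcal F_{i-1}]$.

Fix $i$. Generate the particles in $Q_i$ as the first $P$ terms of an i.i.d.\ sequence $x_1,x_2,\dots$, where $P$ is an independent Poisson variable of mean $\lambda$. Let $\omega^j$ consist of $x_1,\dots,x_j$ and all of the particles outside $Q_i$, so that $\omega=\omega^P$. Since $\Pr[P\ge j]\le e^\lambda\Pr[P=j]$, every function $f\ge0$ satisfies
\begin{equation}\label{eq:transfer}
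 \E\bigl[\ind_{P\ge j}f(\omega^j)\bigr]\le e^\lambda\,\E f(\omega).
\end{equation}
The same bound holds with $f(\omega^{j-1})$ on the left, because $P\ge j$ implies $P\ge j-1$.

The variable $F(\omega^0)$ does not depend on the contents of $Q_i$, so $\|D_i\|_p\le2\|F(\omega)-F(\omega^0)\|_p$. Add the particles back one at a time. By Proposition~\ref{prop:one}, H\"older's inequality, and \eqref{eq:transfer},
\begin{align*}
 \|D_i\|_p&\le2\sum_{j\ge1}\bigl\|\ind_{P\ge j}\,K(\omega^j)\bigl(W(\omega^{j-1})+W(\omega^j)\bigr)\bigr\|_p\\
 &\le C\sum_{j\ge1}\Pr[P\ge j]^{1/(3p)}\,\|K\|_{3p}\,\|W\|_{3p}.
\end{align*}
The series converges, so $D_i\prec t^{1-\beta^2+2\delta}\eta^{d-1}$. Now \eqref{eq:burkholder} gives
\[
 F-\E F\prec t^{d/2}\cdot t^{1-\beta^2+2\delta}\,\eta^{d-1}=t^{2-\beta^2-d(1/2-2\delta)}.
\]
Since $\delta<1/4$ and $d\ge3$, the exponent is at most $1/2-\beta^2+6\delta$.
\end{proof}

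\section{Improving the Decay Exponent}\label{sec:boot}

In this section, we use Proposition~\ref{prop:conc} to strengthen its own hypothesis.

\begin{proposition}\label{prop:boot}
The bound \eqref{eq:H} holds for every $\beta<1$.
\end{proposition}

The point is that, if the density is too high, then the links between survivors form a graph with large and comparable degrees. Every link must lose one of its endpoints, and this forces a constant fraction of the survivors to die within a short time.

\begin{lemma}\label{lem:contract}
Assume \eqref{eq:H}, let $\delta\le1/100$, and set
\[
 \beta'=\min\bigl(1-2\delta,\ \tfrac12+\beta^2-8\delta\bigr).
\]
There is a constant $c>0$ such that, for all large $t$ with $n(t-g)\ge t^{-\beta'}$, we have $n(t+g)\le(1-c)\,n(t-g)$.
\end{lemma}

\begin{proof}
Recall that $s=t-g$, and let $\Delta=g\,n(s)$. The assumption on $n(s)$ gives
\[
 \Delta\ge\max\bigl(t^\delta,\ t^{1/2-\beta^2+7\delta}\bigr).
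\]
By \eqref{eq:EF} and Proposition~\ref{prop:conc}, we have $\E F=\Theta(\Delta)$ and $F-\E F\prec t^{-\delta}\Delta$.

Consider the graph of links among the particles that are alive at time $s$. For a function $f$ of a vertex, let $\langle f\rangle$ be the expected sum of $f$ over the vertices that start in the unit cube. The Mecke formula, Observation~\ref{obs:safe}, and \eqref{eq:condition} give
\begin{align*}
 \langle\deg\rangle&=\lambda\int\E\bigl[\ind_{z\in\cS_s}F\bigr]\,\nu(dv)=\Theta\bigl(n(s)\Delta\bigr),\\
 \langle\deg(\deg-1)\rangle&\le\lambda\int\E\bigl[\ind_{z\in\cS_s}F^2\bigr]\,\nu(dv)=O\bigl(n(s)\Delta^2\bigr).
\end{align*}
The $O(t^{-\infty})$ errors have been absorbed using $n(s)\ge1/t$. Since $\Delta\ge1$, it follows that $\langle\deg^2\rangle=O(n(s)\Delta^2)$.

At least one endpoint of every edge is dead at time $t+g$. Counting each edge from such an endpoint, and using translation invariance, we obtain
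\[
 \langle\deg\rangle\le2\,\langle\ind_{\text{dead at }t+g}\cdot\deg\rangle\le2\sqrt{\bigl(n(s)-n(t+g)\bigr)\,\langle\deg^2\rangle}.
\]
Substituting the two estimates gives $n(s)-n(t+g)\ge c\,n(s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
We first show that \eqref{eq:H} implies the same bound with exponent $\beta'$. Suppose that $n(3T)\ge T^{-\beta'}$ for a large $T$. Since $n$ is nonincreasing, Lemma~\ref{lem:contract} applies at every $t\in[T,2T]$. We can choose $\Omega(T^\delta)$ such values of $t$ whose intervals $[t-g,t+g]$ are disjoint. This gives $n(3T)\le\lambda(1-c)^{\Omega(T^\delta)}$, which is a contradiction when $T$ is large.

For $\delta\le1/100$, we have $1/2+\beta^2-8\delta\ge\beta+1/6$. Starting from $\beta=0$, six rounds therefore reach the exponent $1-2\delta$. Since $\delta$ can be arbitrarily small, the proposition follows.
\end{proof}

\section{Completing the Analysis}\label{sec:finish}

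We are now ready to derive the Boltzmann equation. To discard errors of size $O(t^{-\infty})$, we first need a crude lower bound on the density.

\begin{lemma}\label{lem:lower}
For $t\ge1$, we have $n(t)\ge ct^{-d}$.
\end{lemma}

\begin{proof}
Sample a line $x$ from the normalized restriction of $\mu$ to the lines that start in the unit cube. Let $E$ be the set of configurations in which some particle that starts within distance $(C_0+d)t$ of the origin is alive at time $t$. By Lemmas~\ref{lem:local} and~\ref{lem:discrepancy}, with probability at least $1/2$, one of $\omega$ and $\omega\cup\{x\}$ lies in $E$.

By the Mecke formula, the law of $\omega\cup\{x\}$ has density $P/\lambda$ with respect to the law of $\omega$, where $P$ is the number of particles in the unit cube. So the Cauchy--Schwarz inequality gives
\[
 \tfrac12\le\Pr[\omega\in E]+\sqrt{(1+1/\lambda)\Pr[\omega\in E]}.
\]
Hence $c\le\Pr[\omega\in E]\le Ct^dn(t)$.
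\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Take $\delta=1/15$, so that $g=t^{14/15}$, and fix a line $z=(0,v)$. By Proposition~\ref{prop:boot}, our earlier bounds hold for every $\beta<1$. Since $\prec$ absorbs arbitrarily small powers of $t$, we may use them with $\beta=1$. Below, $\eps>0$ is an arbitrarily small constant.

We begin by restoring the directions that were excluded in \eqref{eq:linked}. Let
\[
 N^+=\{y:t<\tau(z,y)\le t+g\},\qquad G=\mu(N^+\cap\cS_s).
\]
By \eqref{eq:flux}, $\E G=gR_s(v)$. The set $A=N^+\setminus N$ satisfies $\mu_u(A)\le Cg\theta$. Combining this with \eqref{eq:tube}, every ball $B$ of radius $\rho\ge1$ has
\[
 \mu_u(A_B)\le Cg\min\bigl(\theta,(\rho/t)^2\bigr)\le Cg\sqrt\theta\,\min(1,\rho/t).
\]
Proposition~\ref{prop:spread} therefore gives $G-F\prec g\sqrt\theta/t=t^{-1/10}$. Proposition~\ref{prop:conc} gives $F-\E F\prec t^{-1/2+6\delta}=t^{-1/10}$. Writing $X=X(s,2g)$ and using Corollary~\ref{cor:degree}, we conclude that
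\begin{equation}\label{eq:GX}
 G-gR_s(v)\prec t^{-1/10}\qquad\text{and}\qquad X\prec t^{-1/15}.
\end{equation}

Next we compute $q_t(v)-q_{t+g}(v)$, which is the probability that $z$ is annihilated during $(t,t+g]$ in $\omega\cup\{z\}$. Apply the Mecke formula to the partner $y$ of $z$. By Observation~\ref{obs:safe}, the two annihilate each other exactly when both are safe in $\omega$ at all times before $\tau(z,y)$. So
\[
 \int_{N^+}\Pr[z,y\in\cS_{t+g}]\,\mu(dy)\ \le\ q_t(v)-q_{t+g}(v)\ \le\ \int_{N^+}\Pr[z,y\in\cS_s]\,\mu(dy)=\E\bigl[\ind_{z\in\cS_s}G\bigr].
\]
If $z$ or $y$ stops being safe during $(s,t+g]$, then some particle $y'$ that is alive at time $s$ has a collision time with it in that interval. Apply the Mecke formula to $y'$ as well. By Observation~\ref{obs:safe}, all three of $z$, $y$, and $y'$ must lie in $\cS_s(\omega)$. The two outer expressions in the display therefore differ by at most $2\,\E[\ind_{z\in\cS_s}X^2]$. From \eqref{eq:GX} and \eqref{eq:condition}, we obtain
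\[
 q_t(v)-q_{t+g}(v)=q_s(v)\bigl(gR_s(v)+O(t^{-1/10+\eps})\bigr)+O(t^{-\infty}).
\]

The same use of the Mecke formula shows that
\[
 0\le q_s(v)-q_t(v)\le\E\bigl[\ind_{z\in\cS_s}X\bigr]\le t^{-1/15+\eps}q_s(v)+O(t^{-\infty}).
\]
This holds uniformly in $v$, so it also holds with $R$ in place of $q$. Since $gR_s(v)=O(t^{-1/15+\eps})$, we can replace $s$ by $t$ within the existing error terms. Noting that $t^{-1/10}=g\,t^{-1-1/30}$, and setting $\gamma=1/31$, we arrive at
\begin{equation}\label{eq:step}
 q_t(v)-q_{t+g}(v)=g\,q_t(v)\bigl(R_t(v)+O(t^{-1-\gamma})\bigr)+O(t^{-\infty}).
\end{equation}

Finally, integrate \eqref{eq:step} against $\lambda\,\nu(dv)$, and use Lemma~\ref{lem:lower} to absorb the last term. This gives
\[
 n(t+g)=n(t)\bigl(1-\kappa_t\,g\,n(t)+O(g\,t^{-1-\gamma})\bigr),
\]
where
\[
 \kappa_t=\sigma\,\frac{\iint|v-v'|\,q_t(v)q_t(v')\,\nu(dv)\,\nu(dv')}{\bigl(\int q_t\,d\nu\bigr)^2}\in[a\sigma,2\sigma].
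\]
Since $(g\,n(t))^2=O(t^{-2/15+\eps})=O(g\,t^{-1-\gamma})$, taking reciprocals yields
\begin{equation}\label{eq:reciprocal}
 \frac1{n(t+g)}=\frac{1+O(g\,t^{-1-\gamma})}{n(t)}+\kappa_t\,g.
\end{equation}

Starting from a large constant $t_0$, define $g_i=t_i^{14/15}$ and $t_{i+1}=t_i+g_i$. The series $\sum_ig_it_i^{-1-\gamma}$ converges, so iterating \eqref{eq:reciprocal} shows that $1/n(t_i)=O(t_i)$. Inserting this bound into the error term of \eqref{eq:reciprocal} and summing, we get
\[
 \frac1{n(t_i)}=\sum_{j<i}\kappa_{t_j}g_j+O\bigl(t_i^{1-\gamma}\bigr).
\]
The function $n$ is monotone, and $t_{i+1}/t_i=1+t_i^{-1/15}$, so these values determine $n(t)$ for all large $t$ to the same accuracy.

In particular, $n(t)=\Theta(1/t)$. It follows that $R_t(v)=\Theta(1/t)$ uniformly in $v$, and \eqref{eq:step} becomes Theorem~\ref{thm:general}. When $\nu$ is uniform on the unit sphere, $q_t$ is constant on the support of $\nu$, so $\kappa_t=\kappa$ for every $t$. Then $1/n(t)=\kappa t+O(t^{1-\gamma})$, which is Theorem~\ref{thm:main}.
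\end{proof}

\end{document}
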